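\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Fb}{\mathbf F}
\newcommand{\qf}{\mathfrak q}
\newcommand{\pa}{\partial}
\newcommand{\ind}{\mathbf 1}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}

\title[Failure of soliton resolution for wave maps]{On the failure of soliton resolution for energy-critical wave maps into general targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

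\begin{abstract}
The soliton resolution conjecture predicts that along any sequence of times tending to the end of its lifespan, a finite energy wave map on $\R^{1+2}$ splits, after extraction, into finitely many solitons and a radiation term. We show that this is false for general targets. For every finite $k$ we construct a closed manifold with a $C^k$ metric and a smooth global wave map into it with the following behaviour. Along one sequence of times it resolves into one soliton and radiation. Along another, a prescribed amount of energy lies in a neck and belongs neither to a soliton nor to the radiation. The same happens at a finite time singularity, and for a smooth complete target of bounded geometry. The case of closed $C^\infty$ targets is not decided here.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Wave maps, bubbles, and soliton resolution}

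We consider wave maps from $\R^{1+2}$ into a Riemannian manifold $(\Nc,g)$. In local coordinates they solve
\begin{equation}\label{wm}
\pa_t^2u^a-\Delta u^a+\Gamma^a_{bc}(u)\left(\pa_tu^b\pa_tu^c-\nabla u^b\cdot\nabla u^c\right)=0 .
\end{equation}
We write $\pa u=(\pa_tu,\nabla u)$ and $e[u]=\frac12|\pa u|_g^2$. The energy $E(u)=\int_{\R^2}e[u]\,dx$ is conserved and invariant under scaling. The solitons, or bubbles, are the Lorentz transforms of finite energy harmonic maps $\R^2\to\Nc$.

Two situations will be treated together. If $u$ is global we let $T_+=\infty$ and $B_t=\{|x|\le t/2\}$. If $u$ blows up at the origin of space-time we let $T_+=0$ and $B_t=\{|x|\le|t|\}$. View $\Nc$ as a submanifold of a Euclidean space. In its form that allows the profiles to depend on the sequence, the soliton resolution conjecture says that every sequence $t_n\to T_+$ has a subsequence along which
\begin{equation}\label{sr}
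\pa u(t_n,x)=\pa u_{\rm rad}(t_n,x)+\sum_{j=1}^J\frac1{\lambda_{j,n}}\,\pa Q_j\Big(0,\frac{x-x_{j,n}}{\lambda_{j,n}}\Big)+o_{L^2}(1).
\end{equation}
The $Q_j$ are solitons. The radiation $u_{\rm rad}$ is a dispersive wave if $T_+=\infty$ and is continuous in the energy space up to $t=0$ if $T_+=0$. In both cases its energy in $B_t$ tends to zero. So \eqref{sr} implies that, for some $f_1,\dots,f_J\in L^2(\R^2)$,
\begin{equation}\label{srweak}
|\pa u(t_n,x)|\le\sum_{j=1}^J\frac1{\lambda_{j,n}}f_j\Big(\frac{x-x_{j,n}}{\lambda_{j,n}}\Big)+o_{L^2}(1)\qquad\text{on }B_{t_n}.
\end{equation}

Solutions of small energy are global, by the work of Tao \cite{Tao} and Tataru \cite{Tat}. For smooth closed targets, Sterbenz and Tataru \cite{ST} proved that a solution which blows up or does not scatter contains a bubble. For round spheres, Grinis \cite{Gr} showed that along \emph{one} sequence of times the bubbles account for all the energy strictly inside the light cone. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the resolution at \emph{all} times for blow-up solutions into $\Sp^2$ with energy close to that of the ground state. The equivariant theory for $\Sp^2$ went through the same stages: one bubble \cite{St}, one sequence of times \cite{Co,JK}, and all times \cite{DKMM,JL}.

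The known negative results concern the uniqueness of the profiles. Engelstein and Mendelson \cite{EM}, following an example of Topping \cite{Top} for the heat flow, constructed a wave map into a warped product that has different bubbles along different sequences. Chen, Holmer and Shen \cite{CHS5,CHS3} recently obtained solitons whose shape does not converge for the focusing energy-critical wave equation. These results show that the $Q_j$ in \eqref{sr} must be allowed to depend on the sequence. They leave \eqref{sr} itself open. We show that for general targets even \eqref{srweak} can fail, and that it can fail for a solution which does resolve along another sequence of times.

\subsection{Loss of energy in a neck}

Below, $M>0$ is an absolute constant, defined in \eqref{bubble}.

\begin{theorem}[Global solution]\label{th:global}
Let $k\ge2$ be an integer and let $D>0$. There exist a closed manifold $\Nc$ with a $C^k$ Riemannian metric, harmonic maps $Q^\pm:\R^2\to\Nc$ with $E(Q^-)=M$ and $E(Q^+)=M+D$, and a finite energy wave map $u\in C^\infty(\R^{1+2},\Nc)$, such that the following holds with $T_+=\infty$ and $\mu_n=1$.
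\begin{enumerate}
\item \emph{At all times.} As $t\to T_+$,
$$\int_{B_t}e[u](t)\,dx\to M+D,\qquad\int_{B_t}|\pa_tu(t)|^2dx\to0 .$$
\item \emph{Resolution along one sequence.} There are $t_n'\to T_+$ such that $u(t_n',\mu_n\cdot)\to Q^+$ strongly in $H^1_{\rm loc}$.
\item \emph{A neck along another.} There are $t_n\to T_+$, $\alpha_n\to0$ and $\lambda_n\in(0,\mu_n)$ such that $2\pi\alpha_n^2\log(\mu_n/\lambda_n)\to D$ and
\begin{equation}\label{neck}
e[u](t_n)=e\big[Q^-(\cdot/\lambda_n)\big]+\frac{\alpha_n^2}{|x|^2}\ind_{\lambda_n<|x|<\mu_n}+o_{L^1}(1)\qquad\text{on }B_{t_n}.
\end{equation}
Neither \eqref{sr} nor \eqref{srweak} holds along any subsequence of $(t_n)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Blow-up solution]\label{th:blowup}
For the same target there is a finite energy wave map on $(-\infty,0)\times\R^2$ that satisfies \textup{(i)--(iii)} with $T_+=0$ and some scales $\mu_n\to0$. It is smooth in $\{|x|<|t|\}$. On compact time intervals it is a uniform limit, in the energy norm, of smooth wave maps.
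\end{theorem}

\begin{theorem}[Smooth target]\label{th:bg}
Both statements also hold for a complete $C^\infty$ metric on $\Nc=\R^2\times\mathbb T^2\times\Sp^2$ that has positive injectivity radius and whose curvature is bounded together with all its covariant derivatives.
\end{theorem}

\subsection*{Comments}

\emph{Size of the defect.} The only bubble at time $t_n$ carries the fraction $M/(M+D)$ of the energy in the cone, which can be as small as we wish. The rest is spread over a diverging number of dyadic scales. To our knowledge this is the first wave map for which the bubbles are shown not to account for the energy inside the cone. Energy-carrying necks are known for Palais--Smale sequences \cite{Pa} and for Sacks--Uhlenbeck approximations \cite{LW}. Here they are formed and reabsorbed infinitely often by a single solution.

\emph{What is not proved.} We say nothing about closed $C^\infty$ targets such as the round sphere, and our construction cannot reach them. On a closed manifold it needs a function whose critical values fill an interval. Sard's theorem excludes this in the class $C^\infty$. It is possible in the class $C^k$ if the dimension is large in terms of $k$, as Whitney \cite{Wh} discovered. The theorems thus show that a proof of \eqref{sr} for all smooth closed targets has to use both compactness and a number of derivatives that grows with the dimension.

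\subsection*{Method and novelties}
In our targets, a bubble located over a point $P$ of a flat base has energy $M+2\pi F(P)$. We let its scale shrink and then grow at a small speed $v$, so that $\lambda(t)\approx v|t|$. At the same time we let $P=\gamma(\log\lambda)$ follow a gradient line $\gamma$ of $F$. Outside the bubble, the base and sphere components are then close to
\begin{equation}\label{tails}
p=\gamma(\log r),\qquad z=v^2\Big(\frac{t^2}{r^2}-\frac12\Big).
\end{equation}
The first is approximately a static logarithm. The second, divided by $r^2$, is the six-dimensional resonance studied by Collot, Duyckaerts, Kenig and Merle \cite[Section 4]{CDKM}. Neither emits radiation, and the energy of each diverges logarithmically. They can therefore store the energy that the bubble releases as $F(P)$ decreases.

The main new point is a cancellation. Each field in \eqref{tails} exerts a quadratic force on the scale. The two forces have opposite signs, and they cancel when $|\nabla F|=v^2$ (Lemma \ref{lem:slide}). The bubble can then move a fixed amount of energy into the neck and take it back while exchanging only $o(1)$ energy with radiation.

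To make this exact, we prescribe the solution on the axis $r=0$ and solve the equation with $r$ as the evolution variable. This device is familiar from one-dimensional control theory \cite{Zu}. The target is flat near the poles of the sphere, so the problem is linear away from the bubble. The speed of the scale is changed by the quadratic effect of small wave packets, an idea that is also used in \cite{CHS5,CHS3}.

\section{Notation and preliminaries}

\subsection{Notation}
We use polar coordinates $(r,\theta)$ and write $s=\log r$,
$$\Box_\ell=\pa_t^2-\pa_r^2-\frac1r\pa_r+\frac{\ell^2}{r^2},\qquad\langle f,f\rangle=|f_s|^2-r^2|f_t|^2,\qquad\hat f(\omega)=\int e^{i\omega t}f(t)\,dt .$$
The small parameters are $v$ and $\alpha=v^2$. Implicit constants do not depend on them, and $o(\cdot)$ refers to $v\to0$. In Section \ref{sub:side} and Section \ref{sec:core}, where functions live on fixed compact sets, $O(\varepsilon)$ means a bound $C_j\varepsilon$ in $C^j$ for every $j$.

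\subsection{The targets and the equivariant system}
View $\Sp^2$ as the cylinder $\{(\xi,\vartheta)\in\R\times\Sp^1\}$ with two poles added. Fix a smooth function $H_0>0$ with $H_0(\xi)=e^{-2|\xi|}$ for $|\xi|\ge\frac12$. Fix an even function $H_1\in C_c^\infty((-\frac12,\frac12))$ with $0\le H_1\le\frac34$ and $\int H_1=\frac12$, and fix $\epsilon_0>0$ with $\epsilon_0H_1\le H_0/2$. Given a bounded function $F:\R^d\to[-\epsilon_0,\infty)$, we equip $\R^d_p\times\R^2_q\times\Sp^2$ with the metric
\begin{equation}\label{metric}
g_F=|dp|^2+\sum_\pm G_\pm(\xi)\,dq_\pm^2+H(p,\xi)(d\xi^2+d\vartheta^2),
\end{equation}
where $G_\pm=1\pm H_1$ and $H(p,\xi)=H_0(\xi)+F(p)H_1(\xi)$.

We consider maps for which $\vartheta=2\theta$ and $(p,q,\xi)$ depends only on $(t,r)$. The action is then a multiple of
$$\iint\Big(\langle p,p\rangle+\sum_\pm G_\pm\langle q_\pm,q_\pm\rangle+H\big(\langle\xi,\xi\rangle+4\big)\Big)ds\,dt .$$
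With $\xi=2s+\eta$, equation \eqref{wm} becomes
\begin{align}
p_{ss}-r^2p_{tt}&=\tfrac12\nabla F(p)H_1(\xi)\big(\langle\xi,\xi\rangle+4\big),\label{eqp}\\
(G_\pm q_{\pm,s})_s-r^2(G_\pm q_{\pm,t})_t&=0,\label{eqq}\\
(H\eta_s)_s-r^2(H\eta_t)_t&=\tfrac12H_\xi\langle\eta,\eta\rangle-2H_1(\xi)\nabla F(p)\cdot p_s+\tfrac12\sum_\pm G_\pm'(\xi)\langle q_\pm,q_\pm\rangle .\label{eqeta}
\end{align}
Let $Q_{P,\lambda}$ be the map $p=P$, $q=0$, $\xi=2\log(r/\lambda)$. It is harmonic if $\nabla F(P)=0$, and for every $P$
\begin{equation}\label{bubble}
E(Q_{P,\lambda})=M+2\pi F(P),\qquad M=4\pi\int H_0 .
\end{equation}

The metric is Euclidean in the \emph{inner cap} $\xi<-\frac12$ and in the \emph{outer cap} $\xi>\frac12$, poles included. In the inner cap the system reads $\Box_0p=\Box_0q=\Box_2w=0$ with $w=e^\xi$. In the outer cap we use the Cartesian coordinate $ze^{2i\theta}$ on $\Sp^2$. Here $z$ is real, $|z|=e^{-\xi}<e^{-1/2}$, and $z$ may change sign. For $U=(p,q,z)$ the system reads
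$$\Lc U:=(\Box_0p,\Box_0q,\Box_2z)=0,$$
and the energy norm is
$$\|U(t)\|^2=\int_0^\infty\Big(|U_t|^2+|U_r|^2+\frac{4z^2}{r^2}\Big)r\,dr .$$
Sums of maps are always taken in these coordinates.

\subsection{Slides}
Fix $K=D/2\pi$. We need long gradient lines of small constant slope along which $F$ goes from $0$ to $K$.

\begin{definition}\label{def:slide}
A \emph{sequence of slides} consists of numbers $\alpha\to0$ and $L>0$, functions $F:\R^d\to[-\epsilon_0,K+1]$, smooth curves $\gamma:\R\to\R^d$ and intervals $I\subset[-L,0]$, all depending on an index $n$ that we usually omit. We require the following, with constants $C_j$ independent of $n$.
\begin{itemize}
\item[(S1)] $\gamma=0$ on $[-1,\infty)$, $\gamma$ is constant on $(-\infty,1-L]$, and $|\gamma^{(j)}|\le C_j\alpha$ for $j\ge1$.
\item[(S2)] On each ball $B(\gamma(\sigma),\sqrt\alpha)$ the function $F$ is smooth and $|\nabla^jF|\le C_j\alpha^{1-(j-1)/4}$ for $j\ge1$. It equals $K$ on the ball with $\sigma=0$ and $0$ on the ball with $\sigma=-L$.
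\item[(S3)] $\gamma'=\nabla F(\gamma)$ and $|\gamma'|=\alpha$ on $I$, and $L-|I|=o(1/\alpha)$.
\end{itemize}
\end{definition}

Differentiating the equation in (S3), and integrating $(F\circ\gamma)'$, we obtain
\begin{equation}\label{slidecons}
|\gamma^{(j)}|\lesssim_j\alpha^{7/4}\ \text{ on }I\ \ (j\ge2),\qquad F(\gamma(\sigma))=K+\alpha^2\sigma+o(1)\ \text{ on }[-L,0].
\end{equation}
In particular $\alpha^2L\to K$.

\begin{proposition}\label{pr:target}
Let $k\ge2$. There exist $d$, a sequence of slides $(F_n,\gamma_n)$ in $\R^d$, real numbers $y_n$, and a function $\Fb:\R^d\times\R\to[-\epsilon_0,K+1]$ such that
\begin{equation}\label{bigF}
\Fb(p,y)=F_n(p)\ \text{ for $y$ near }y_n,\qquad\Fb(0,y)=K,\quad\nabla\Fb(0,y)=0\ \text{ for all }y .
\end{equation}
One can arrange either of the following: \textup{(a)} $\Fb$ is $C^k$ and periodic with respect to a lattice of $\R^{d+1}$; \textup{(b)} $d=1$, and $\Fb$ is smooth with all derivatives bounded.
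\end{proposition}

The proof is in Appendix \ref{app}. The target of Theorems \ref{th:global} and \ref{th:blowup} is $\mathbb T^{d+1}\times\mathbb T^2\times\Sp^2$ with the metric $g_\Fb$ of case (a). The target of Theorem \ref{th:bg} is $\R^2\times\mathbb T^2\times\Sp^2$ with the metric $g_\Fb$ of case (b). We construct all maps in the universal cover.

\subsection{The sideways Cauchy problem}\label{sub:side}
For $r>0$, \eqref{eqp}--\eqref{eqeta} is a one-dimensional semilinear wave system in which $r$ can serve as time. The solution at $(t_0,r_0)$ then depends only on the region $|t-t_0|\le r_0-r$. The usual energy estimates and Gronwall's lemma give uniqueness and the following stability statement.

\begin{lemma}\label{lem:stab}
Fix $\Omega=\{\frac12\le r\le R_1,\ |t|+r\le R_2\}$. Consider systems $X_{ss}-r^2X_{tt}=\Phi(t,s,X,X_s,X_t)$ for which each derivative of $\Phi$ is uniformly bounded on bounded sets. Suppose that $X_{\rm app}=O(1)$ solves the system on $\Omega$ up to $O(\varepsilon)$, and that it matches given Cauchy data on $r=\frac12$ up to $O(\varepsilon)$. If $\varepsilon$ is small, the solution $X$ with these data is smooth on $\Omega$ and $X=X_{\rm app}+O(\varepsilon)$.
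\end{lemma}

\emph{Axis data} are smooth functions $P(t)\in\R^d$, $\qf(t)\in\R^2$ and $\lambda(t)>0$. They determine the following solution of the inner cap equations, which defines a smooth map near $r=0$:
\begin{equation}\label{inner}
(p,q)=\frac1\pi\int_0^\pi(P,\qf)(t+r\cos\phi)\,d\phi,\qquad w=\frac{8r^2}{3\pi}\int_0^\pi\frac{\sin^4\phi}{\lambda(t+r\cos\phi)^2}\,d\phi .
\end{equation}
Where $\lambda$ is close to $1$, this map stays in the inner cap for $r\le\frac23$, and it provides Cauchy data on $r=\frac12$. Suppose that it continues to a smooth wave map on each of the sets
$$\Omega(t_0)=\{r\le4\lambda(t_0),\ |t-t_0|+r\le5\lambda(t_0)\}.$$
By uniqueness these continuations agree on overlaps. They define a wave map on $\{r<4\lambda(t)\}$, which we call the \emph{core solution}.

\section{The solution near the bubble}\label{sec:core}

In this section we rescale so that the bubble has size about $1$.

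\subsection{Uniform motion of the scale}

\begin{lemma}\label{lem:slide}
Consider a slide with $\alpha$ small. Let $\sigma_0\in[-L,0]$ and $P_0=\gamma(\sigma_0)$, and take the axis data
$$\lambda=1+vt,\qquad P=\gamma(\sigma_0+\log\lambda),\qquad\qf=0\qquad(|t|\le5).$$
The solution exists on $\Omega(0)$ and equals $Q_{P_0,1}+O(v)$. For $r\ge\frac32$, with $f=z-(\lambda^2r^{-2}-\alpha/2)$,
\begin{equation}\label{rough}
p=\gamma(\sigma_0+s)+O(\alpha),\qquad f=O(\alpha^2).
\end{equation}
If $[\sigma_0-2,\sigma_0+2]\subset I$, then for some constant $c=O(1)$,
\begin{equation}\label{fine}
p=\gamma(\sigma_0+s)+O(\alpha^{7/4}),\qquad f=c\,\alpha^2r^{-2}+O(\alpha^2v).
\end{equation}
\end{lemma}

\begin{proof}
By uniqueness, $q=0$.

\step{1}{A self-similar solution} Let
$$\xi^v=2s+\eta^v=2\log\frac{2r}{\lambda+\sqrt{\lambda^2-v^2r^2}} .$$
Up to a constant this is $-2\operatorname{arccosh}(\lambda/vr)$. Hence $\xi^v_{ss}=r^2\xi^v_{tt}$ and $\langle\xi^v,\xi^v\rangle=4$. When $F$ is constant and $q=0$, \eqref{eqeta} is equivalent to $H(\xi_{ss}-r^2\xi_{tt})+\frac12H_\xi(\langle\xi,\xi\rangle-4)=0$, so $\xi^v$ solves it. The function $e^{\xi^v}$ equals $w$ in \eqref{inner}. Indeed both are analytic solutions of $\Box_2w=0$, and their power series in $r$ are determined by the common first term $r^2\lambda^{-2}$. We have $\eta^v=-2\log\lambda+O(\alpha)$ and, for $r\ge\frac12$,
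\begin{equation}\label{zv}
e^{-\xi^v}=\frac{\lambda^2}{r^2}-\frac\alpha2-\frac{\alpha^2r^2}{16}+O(\alpha^2v).
\end{equation}

\step{2}{Proof of \eqref{rough}} Write $p=P_0+\alpha\tilde p$, $F(p)=F(P_0)+\alpha^2\tilde F(\tilde p)$ and $\bar H=H(P_0,\cdot)$. By (S2), the vector $\mathbf n=\nabla\tilde F(0)$ is bounded, and $\nabla\tilde F=\mathbf n+O(\alpha^{3/4})$ on bounded sets. With $H=\bar H+\alpha^2\tilde F(\tilde p)H_1$, the system is
\begin{align}
\tilde p_{ss}-r^2\tilde p_{tt}&=\tfrac12\nabla\tilde F(\tilde p)H_1(\xi)\big(\langle\xi,\xi\rangle+4\big),\label{pt}\\
(H\eta_s)_s-r^2(H\eta_t)_t-\tfrac12H_\xi\langle\eta,\eta\rangle&=-2\alpha^2H_1(\xi)\nabla\tilde F(\tilde p)\cdot\tilde p_s .\label{et}
\end{align}
By (S1) the Cauchy data of $\tilde p$ are $O(1)$. Let $\tilde p_1$ have the same data and solve \eqref{pt} with right-hand side $4H_1(2s)\mathbf n$. Then $(\tilde p_1,0)$ is an approximate solution with error $O(v)$. Lemma \ref{lem:stab} gives existence, $\tilde p=O(1)$ and $\eta=O(v)$.

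Now regard $\tilde p$ as a given coefficient in \eqref{et}. The function $\eta^v$ has the right Cauchy data and solves this equation up to $O(\alpha^2)$. So $\eta=\eta^v+O(\alpha^2)$, and \eqref{rough} follows from \eqref{zv} and (S1).

\step{3}{The base component} From now on $[\sigma_0-2,\sigma_0+2]\subset I$. Then $|\mathbf n|=1$, and by \eqref{slidecons}
\begin{equation}\label{gammalin}
\gamma(\sigma_0+\sigma)=P_0+\alpha\sigma\mathbf n+O(\alpha^{7/4})\qquad(|\sigma|\le2).
\end{equation}
Define $\Pi$ by $\Pi''(s)=4H_1(2s)$ and $\Pi=0$ for $s\le-\frac14$. Since $\Pi''$ is even and has integral $1$, we have $\Pi(s)=s$ for $s\ge\frac14$. Let
$$\tilde p_{\rm app}=\big(\Pi(s-\log\lambda)+\log\lambda\big)\mathbf n .$$
Its second time derivative is $O(\alpha)$. By Step 2, $\xi=2(s-\log\lambda)+O(\alpha)$ and $\langle\xi,\xi\rangle=4+O(\alpha^2)$. Thus $\tilde p_{\rm app}$ solves \eqref{pt} up to $O(\alpha^{3/4})$. By \eqref{inner} and \eqref{gammalin} it matches the Cauchy data to the same order. Hence $\tilde p=\tilde p_{\rm app}+O(\alpha^{3/4})$. For $r\ge\frac32$ we have $\tilde p_{\rm app}=s\,\mathbf n$, which gives the first half of \eqref{fine}.

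\step{4}{The cancellation} By Step 3, the right-hand side of \eqref{et} is
$$-2\alpha^2H_1(2s)\Pi'(s)+O(\alpha^2v)=-\tfrac14\alpha^2\big(\Pi'^2\big)'+O(\alpha^2v).$$
Define $Z(s)$ by $\bar H(2s)Z'=-\frac14\Pi'^2$ and $Z=0$ for $s\le-\frac14$. Recall that $\eta^v=O(v)$, and that $\eta^v$ annihilates the left-hand side of \eqref{et} when $H$ is replaced by $\bar H$. At $\eta^v+\alpha^2Z$, the left-hand side therefore equals $\alpha^2(\bar H(2s)Z')'+O(\alpha^2v)$. Lemma \ref{lem:stab} gives $\eta=\eta^v+\alpha^2Z+O(\alpha^2v)$.

For $s\ge\frac14$ we have $\bar H(2s)=r^{-4}$ and $\Pi'=1$, so $Z=-c-r^4/16$ with $c$ bounded. Consequently
$$z=e^{-\xi^v}\big(1-\alpha^2Z\big)+O(\alpha^2v)=e^{-\xi^v}+\frac{c\,\alpha^2}{r^2}+\frac{\alpha^2r^2}{16}+O(\alpha^2v).$$
The term in $r^2$ cancels the one in \eqref{zv}. This proves \eqref{fine}.
\end{proof}

\subsection{Change of speed}
Fix a smooth even convex function $\rho$ with $\rho(t)=|t|$ for $|t|\ge1$, and let $\rho_+(t)=\frac12(t+\rho(t))$. For $A\in\R$, let $\mathbf e(A)=(\sqrt A,0)$ if $A\ge0$ and $\mathbf e(A)=(0,\sqrt{|A|})$ if $A\le0$.

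\begin{lemma}\label{lem:kick}
There are $R\ge7$, an even function $\varphi\in C_c^\infty((6-R,R-6))$ and constants $c_+>0>c_-$ with the following property. Suppose that $F$ is identically $0$ or identically $K$ near $P_0$. Let $\beta$ be a fixed smooth function, let $A$ vary in a bounded set, and take the axis data
\begin{equation}\label{kickdata}
\lambda=1+v\beta(t),\qquad P=P_0,\qquad\qf=\sqrt v\,\mathbf e(A)\varphi(t)\qquad(|t|\le R+6).
\end{equation}
For small $v$ the solution exists on $\{r\le5,\ |t|+r\le R+6\}$, depends continuously on $A$, and equals $Q_{P_0,1}+O(\sqrt v)$. Moreover, with $\pm$ the sign of $A$,
$$\eta=v\big(\eta_1+|A|\eta_\pm\big)+O(v^2).$$
The functions $\eta_1,\eta_\pm$ do not depend on $v$ or $A$. The functions $\eta_\pm$ vanish for $|t|\ge R-1$, and
\begin{equation}\label{cpm}
\int r^{-4}\pa_s\eta_\pm\,dt=c_\pm\qquad\text{at }r=3 .
\end{equation}
\end{lemma}

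\begin{proof}
Here $p=P_0$. Let $\bar H=H(P_0,\cdot)$. Let $q^\pm$ solve $(G_\pm(2s)q_s)_s=r^2G_\pm(2s)q_{tt}$ with axis value $\varphi$. Let $\eta_\pm$ vanish near the axis and solve
\begin{equation}\label{etapm}
\big(\bar H(2s)\eta_s\big)_s-r^2\bar H(2s)\eta_{tt}=\tfrac12G_\pm'(2s)\langle q^\pm,q^\pm\rangle .
\end{equation}
Let $\eta_1$ solve the homogeneous version of \eqref{etapm}, with the Cauchy data obtained by expanding $\log(w/r^2)$ in \eqref{inner} to first order in $v$. Lemma \ref{lem:stab}, applied to $(q/\sqrt v,\eta)$, gives existence, $q/\sqrt v=\mathbf e(A)q^\pm+O(v)$ and $\eta=O(v)$. Applied again to \eqref{eqeta} alone, it gives the expansion of $\eta$. The statement on the support follows from finite speed of propagation.

Integrating \eqref{etapm} in $t$ and $s$ gives \eqref{cpm} with
$$c_\pm=\pm\frac12\iint H_1'(2s)\langle q^\pm,q^\pm\rangle\,dt\,ds .$$
Take $\varphi(t)=\varphi_0(\epsilon t)$, where $\varphi_0\in C_c^\infty$ is even and nonzero. The difference $q^\pm-\varphi$ solves the equation of $q^\pm$ with a source, and with first derivatives at $r=\frac12$, of size $\epsilon^{3/2}$ in $L^2(dt)$. By the energy estimate its first derivatives remain of that size for $r\le2$. Hence $\int\langle q^\pm,q^\pm\rangle dt=-\epsilon r^2\|\varphi_0'\|_{L^2}^2+O(\epsilon^2)$, and
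$$c_\pm=\pm\frac\epsilon4\|\varphi_0'\|_{L^2}^2\int H_1(\xi)e^\xi\,d\xi+O(\epsilon^2).$$
We fix $\epsilon$ small and then $R$ large.
\end{proof}

We say that axis data have a \emph{kick} of strength $A$ at time $t_0$ and scale $\tau$ if they take the form \eqref{kickdata} in the variables $(t-t_0)/\tau$ and $r/\tau$. The \emph{window} of the kick is $\{|t-t_0|\le R\tau\}$. Only finitely many functions $\beta$ will occur.

\section{Construction of almost non-radiative solutions}

\subsection{The inhomogeneous wave equation}
Let $S(t,r)$ be smooth and supported in $\{|t|\le T_0,\ r\ge r_0\}$, where $r_0>0$. Assume that $r^2\pa_t^jS$ is bounded for every $j$. Set
\begin{equation}\label{epsj}
\varepsilon_j(S)=2^j\int\sup_{2^{j-1}\le r\le2^{j+1}}\big(|S|+r|\pa_rS|\big)\,dt,\qquad b(t)=\int_0^\infty S(t,r)\,\frac{dr}r .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $\ell\in\{0,2\}$, and let $V$ be the solution of $\Box_\ell V=S$ that vanishes for $r\le r_0$. Then $V$ is smooth, $V=0$ for $r\le|t|-T_0$, and, with an absolute constant,
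$$\sup_t\int_0^\infty\Big(V_t^2+V_r^2+\frac{\ell^2V^2}{r^2}\Big)r\,dr\lesssim\sum_{j\in\mathbb Z}\varepsilon_j(S)^2+\ell\int\frac{|\hat b(\omega)|^2}{|\omega|^3}\,d\omega .$$
\end{lemma}

\begin{proof}
Smoothness and the support property follow by solving in the variable $r$.

\step{1}{A dyadic estimate} Let $J_\ell$ and $H^{(1)}_\ell$ be the Bessel and Hankel functions, the latter on the closed upper half-plane. Let $\mathsf k(x)$ be one of $J_\ell(x)$, $H_0^{(1)}(x)$ and $H_2^{(1)}(x)+4i/(\pi x^2)$. The classical expansions at $0$ and $\infty$ give
$$|\mathsf k(x)|\lesssim|x|^{-1/2},\qquad\Big|\int_0^x\mathsf k(y)y\,dy\Big|\lesssim|x|^{1/2}\qquad(x\in\R\setminus\{0\}).$$
Split $S$ by a dyadic partition of unity in $r$. On each piece use the first bound directly, or the second after an integration by parts. This gives
$$|\omega|\int\Big|\int\mathsf k(\omega r)S(t,r)\,r\,dr\Big|\,dt\lesssim\sum_j\varepsilon_j\min\big(|2^j\omega|^{1/2},|2^j\omega|^{-1/2}\big).$$
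By Schur's test,
\begin{equation}\label{schur}
\int\Big(\int\Big|\int\mathsf k(\omega r)S(t,r)\,r\,dr\Big|\,dt\Big)^2|\omega|\,d\omega\lesssim\sum_j\varepsilon_j^2 .
\end{equation}

\step{2}{Comparison with the retarded solution} Let $V^{\rm ret}e^{i\ell\theta}$ be the solution of the wave equation on $\R^{1+2}$ with source $Se^{i\ell\theta}$ that vanishes for $t<-T_0$. Use Duhamel's formula, Plancherel's theorem for the Hankel transform, and \eqref{schur} with $\mathsf k=J_\ell$. They show that its energy is $\lesssim\sum\varepsilon_j^2$ at all times.

For $\operatorname{Im}\omega>0$, the resolvent has the kernel $\frac{i\pi}2J_\ell(\omega\min(r,r'))H_\ell^{(1)}(\omega\max(r,r'))$. Therefore, for $r\le r_0$,
$$\hat V^{\rm ret}-\hat V=a(\omega)J_\ell(\omega r),\qquad a(\omega)=\frac{i\pi}2\int H_\ell^{(1)}(\omega r')\hat S(\omega,r')\,r'\,dr' .$$
Both sides solve Bessel's equation, so the identity holds for all $r$. For fixed $r$ and $0\le\operatorname{Im}\omega\le1$, the right-hand side is $O(|\omega|^{-1/2})$ near $0$ and decays rapidly at infinity. We may thus invert the transform on the real line:
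$$V^{\rm ret}-V=\frac1{2\pi}\int_\R e^{-i\omega t}a(\omega)J_\ell(\omega r)\,d\omega .$$
By Plancherel's theorem again, the energy of this free wave is $\lesssim\int|a|^2|\omega|\,d\omega$. If $\ell=0$ we conclude by \eqref{schur}. If $\ell=2$, then \eqref{schur} applies to $a(\omega)-2\hat b(\omega)/\omega^2$, and the lemma follows.
\end{proof}

\subsection{Extension of a core solution}\label{sub:ext}
Consider axis data with $\lambda\le1$ and $|\lambda'|\le v$. Assume that the core solution exists and lies in the outer cap for $\frac74\lambda\le r<4\lambda$, where we denote it by $U^c$. Let
$$U_0=(p_0(r),0,z_0),\qquad z_0=\frac{\lambda(t)^2}{r^2}-\frac\alpha2\,\kappa(t)\zeta(vr).$$
Here $\zeta$ is a fixed smooth cut-off, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The functions $p_0$ and $\kappa\in C_c^\infty(\R,[0,1])$ will be specified later. The derivatives of $\kappa$ will be bounded and supported in windows of kicks of scale $1$ or $\frac12$. We have
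\begin{equation}\label{boxz0}
\Box_2z_0=\frac{(\lambda^2)''-2\alpha\kappa}{r^2}-\frac\alpha2\kappa''\zeta(vr)+\alpha\kappa\,\mathcal R(r),\qquad|\mathcal R|+r|\mathcal R'|\lesssim\frac{\ind_{r\ge1/v}}{r^2}.
\end{equation}

Let $\chi$ be a fixed smooth function of $r/\lambda(t)$, equal to $0$ for $r\le2\lambda$ and to $1$ for $r\ge3\lambda$. Define
$$S=\Lc\big(\chi(U^c-U_0)\big)\ \text{ for }r<4\lambda,\qquad S=-\Lc U_0\ \text{ for }r>3\lambda .$$
The two formulas agree on the overlap, since $\Lc U^c=0$. Let $V$ solve $\Lc V=S$ and vanish near the axis. Since $4|\lambda'|<1$, uniqueness gives $V=\chi(U^c-U_0)$ for $r<4\lambda$. Hence
\begin{equation}\label{glue}
u=\text{core solution for }r<4\lambda(t),\qquad u=U_0+V\ \text{ for }r>3\lambda(t)
\end{equation}
is a smooth wave map on $\R^{1+2}$, provided that $U_0+V$ stays in the outer cap. The last component of $V$ satisfies $|V^z|^2\le2\int|V^z\pa_rV^z|\,dr\lesssim\|V(t)\|^2$. So if $v$ and $\sup_t\|V(t)\|$ are small, then $|z|\le\frac14$ for $r\ge3\lambda$, as required.

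Let $b$ be defined by \eqref{epsj} for the last component of $S$, and let $f=z^c-z_0$. From the identity $r^{-1}(h''+h'/r-4h/r^2)=(r^{-2}(rh'+2h))'$ we obtain
\begin{equation}\label{bformula}
b(t)=-\frac{f_s+2f}{r^2}\Big|_{r=3\lambda}+\int_0^{3\lambda}\pa_t^2(\chi f)\,\frac{dr}r-\int_{3\lambda}^\infty\Box_2z_0\,\frac{dr}r .
\end{equation}
The first term vanishes when $f$ is a multiple of $r^{-2}$.

Let $W$ be the window of a kick of scale $\tau$ and strength $A$. In the rescaled variables, Lemma \ref{lem:kick} gives $f=-vr^{-2}(\eta_1+2\beta+|A|\eta_\pm)+O(v^2)$ in $C^2$. By \eqref{boxz0}, the last integral in \eqref{bformula} is $v\beta''/9+O(v^2|\log v|)$ in these variables. When we integrate \eqref{bformula} over $W$, the function $\eta_\pm$ contributes only through the first term. Using \eqref{cpm} we find
\begin{equation}\label{bkick}
|b|\lesssim\frac v{\tau^2}\ \text{ on }W,\qquad\int_Wb\,dt=\frac v\tau\big(c_\beta+c_\pm|A|+o(1)\big),
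\end{equation}
where $c_\beta$ depends only on $\beta$ and $F(P_0)$. We fix $A_*$ such that $|c_\pm|A_*\ge|c_\beta|+1$ for all the kicks used below, and we take $|A|\le A_*$. The integral in \eqref{bkick} is continuous in $A$. For small $v$ it is at least $v/2\tau$ when $A=A_*$, and at most $-v/2\tau$ when $A=-A_*$.

\begin{definition}\label{def:ep}
An \emph{episode} of size $\varepsilon$ from scale $\mu$ to scale $\mu'\in\{\mu,\mu/2\}$ is a smooth equivariant wave map $u$ on $\R^{1+2}$, together with a compact interval $\Ic$, such that:
\begin{itemize}
\item $u$ lies in the outer cap, with $|z|\le\frac14$, for $r\ge3\mu$;
\item $u=Q_{0,\mu}+V$ before $\Ic$ and $u=Q_{0,\mu'}+V$ after $\Ic$;
\item for $t\notin\Ic$ we have $\Lc V=0$, $\|V(t)\|\le\varepsilon$, and $V=0$ for $r\le8\mu+\operatorname{dist}(t,\Ic)$.
\end{itemize}
\end{definition}

\subsection{Excursion along a slide}

\begin{proposition}\label{pr:exc}
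Consider a sequence of slides. For $\alpha$ small there is an episode $u$ for the metric $g_F$, of size $o(1)$, from scale $1$ to scale $1$, with the following property. There is a function $\lambda(t)\in[e^{-L},1]$ with $\lambda(0)=e^{-L}(1+o(1))$ such that, with $P=\gamma(\log\lambda)$ and uniformly in $t\in\R$,
\begin{equation}\label{density}
e[u](t)=e\big[Q_{P(t),\lambda(t)}\big]+\frac{\alpha^2}{r^2}\ind_{\lambda(t)<r<1}+o_{L^1}(1),\qquad\|\pa_tu(t)\|_{L^2}=o(1).
\end{equation}
\end{proposition}

\begin{proof}
\step{1}{Choice of the data} Let $\lambda_*=e^{-L}$ and $T=(1-\lambda_*)/v$. Define the even axis data
\begin{gather*}
\lambda(t)=\begin{cases}\lambda_*\big(1+v\rho(t/\lambda_*)\big),&|t|\le T-1,\\1-v\rho_+(T-|t|),&|t|\ge T-1,\end{cases}\qquad P=\gamma(\log\lambda),\\
\qf(t)=\sqrt v\,\big(\mathbf e(A_0)\varphi(t/\lambda_*)+\mathbf e(A_1)\varphi(|t|-T)\big).
\end{gather*}
By (S1) and (S2) they have a kick of scale $\lambda_*$ at $t=0$, with window $W_0$, and kicks of scale $1$ at $t=\pm T$, with windows $\pm W_1$. For $R\lambda_*\le|t_0|\le T-R$ we have $\lambda=\lambda_*+v|t|$ and $\qf=0$ on $\Omega(t_0)$. After rescaling and possibly reversing time, Lemma \ref{lem:slide} applies there with $\sigma_0=\log\lambda(t_0)$. We call such a time $t_0$ \emph{intermediate}, and we call it \emph{good} if moreover $[\sigma_0-2,\sigma_0+2]\subset I$. For $|t_0|\ge T+R$ the solution on $\Omega(t_0)$ is $Q_{0,1}$. So the core solution exists.

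We use Section \ref{sub:ext} with $p_0=\gamma(\log r)$ and with $\kappa$ even, equal to $1$ for $|t|\le T-1$ and to $0$ for $|t|\ge T$. Then $S$ is even in $t$ and vanishes for $|t|\ge T+R$.

\step{2}{The dyadic norms of $S$} We claim that $\sum_j\varepsilon_j(S)^2=o(1)$. There are three contributions.

(a) The kick windows, in the strip $2\lambda\le r\le3\lambda$. By Lemma \ref{lem:kick} they contribute $O(\sqrt v)$ to a bounded number of the $\varepsilon_j$.

(b) The intermediate times in that strip, and the term $\Box_0p_0=-\gamma''(\log r)/r^2$ for $r\ge3\lambda$. Both are supported in $\lambda_*\le r\le3$, $|t|\le r/v$. By \eqref{rough} and (S1), they satisfy $|S|+r|\pa_rS|\lesssim\alpha r^{-2}$, and so contribute $O(\alpha/v)=O(\alpha^{1/2})$ to $\varepsilon_j$. Suppose that $j\log2$ is at distance at least $5$ from $\R\setminus I$. Then \eqref{fine} and \eqref{slidecons} improve this to $O(\alpha^{7/4}/v)=O(\alpha^{5/4})$. There are $O(\alpha^{-2})$ such indices, and by (S3) only $o(1/\alpha)$ others occur. The sum of squares is $O(\alpha^{1/2})+o(1)$.

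(c) The three terms of \eqref{boxz0}, for $r\ge3\lambda$. The numerator of the first is $O(v)$ and is supported in the windows. A window of scale $\tau$ thus contributes $O(v\tau2^{-j})$ for $2^j\gtrsim\tau$. The second term contributes $O(\alpha2^j)$ for $1\lesssim2^j\lesssim1/v$. The third contributes $O(v2^{-j})$ for $2^j\gtrsim1/v$. The sum of squares is $O(v^2)$.

\step{3}{Choice of $A_0$ and $A_1$} At an intermediate time only the last term of \eqref{boxz0} is present, and it contributes $O(\alpha^2)$ to $b$. Each time derivative of $\chi$ is $O(v/\lambda)$. So \eqref{bformula}, \eqref{rough} and \eqref{fine} give
\begin{equation}\label{bmid}
|b|\lesssim\frac{\alpha^2}{\lambda^2}\ \text{ at intermediate times},\qquad|b|\lesssim\frac{\alpha^2v}{\lambda^2}+\alpha^2\ \text{ at good times}.
\end{equation}
On $W_1$ the function $b$ does not depend on $A_0$. By \eqref{bkick} and the intermediate value theorem we can choose $A_1$ such that $\int_{W_1}b=0$. By \eqref{bmid}, the integral of $|b|$ over the intermediate times is $O(v^3/\lambda_*)$, which is $o(v/\lambda_*)$. Using \eqref{bkick} on $W_0$, we can then choose $A_0$ such that $\int_\R b=0$.

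\step{4}{The low frequencies} Since $b$ is even and has mean zero, $\hat b(\omega)=\int(\cos\omega t-1)b(t)\,dt$. We split this integral.

Because $\int_{W_1}b=0$, the windows $\pm W_1$ contribute at most $Cv\min(1,|\omega|,T\omega^2)$. The square of this function has integral $O(v^2|\log v|)$ against $|\omega|^{-3}d\omega$.

Divide the remaining times into $W_0$ and dyadic sets of intermediate times. Let $T_i$ be the largest value of $|t|$ on the $i$-th piece, and let $m_i$ be $T_i$ times the integral of $|b|$ over it. These pieces contribute at most $C|\omega|\sum_im_i\min(|T_i\omega|,|T_i\omega|^{-1})$ to $\hat b$. By Schur's test they contribute $O(\sum m_i^2)$ to $\int|\hat b|^2|\omega|^{-3}d\omega$.

For $W_0$ we have $m_i\lesssim v$. At intermediate times $\lambda\ge v|t|$. So \eqref{bmid} gives $m_i\lesssim\alpha$ on every dyadic piece, and $m_i\lesssim\alpha v+\alpha^2T_i^2$ on pieces made of good times. There are $O(\alpha^{-2})$ pieces, and by (S3) all but $O(1/\alpha)$ of them are made of good times. Hence $\sum m_i^2\lesssim\alpha$.

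Lemma \ref{lem:lin} now gives $\sup_t\|V(t)\|=o(1)$. Therefore \eqref{glue} defines an episode of size $o(1)$, with $\Ic=[-T-R-8,T+R+8]$.

\step{5}{The energy density} On $r\le3\lambda(t)$, Lemmas \ref{lem:slide} and \ref{lem:kick} show that $u$ is within $O(\sqrt v)$ of $Q_{P(t),\lambda(t)}$ in the rescaled $C^1$ norm. On $r\ge3\lambda(t)$ we may replace $u$ by $U_0$, by Step 4. There $\|\pa_tz_0\|_{L^2}\lesssim v$. By (S1) and (S3),
$$\tfrac12|\pa_rp_0|^2=\tfrac12\alpha^2r^{-2}\ind_{r<1}+o_{L^1}(1).$$
The term $\lambda^2r^{-2}$ in $z_0$ gives the density of the bubble. The term $-\frac\alpha2\kappa\zeta(vr)$ gives $\frac12\alpha^2r^{-2}\ind_{r<1}$, up to $O(\alpha^2|\log v|)$ in $L^1$. Here we use that $\kappa=1$ whenever $3\lambda<1$. The cross terms are $O(\alpha)$ in $L^1$. This proves \eqref{density}.
\end{proof}

\subsection{Halving the scale}
The next result is needed only for blow-up.

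\begin{proposition}\label{pr:half}
Let $F\equiv K$. For small $v$ there is an episode $u$ from scale $1$ to scale $\frac12$, of size $O(\sqrt v)$, with $p\equiv0$ and $|\Ic|\approx1/v$. For some $\lambda(t)\in[\frac12,1]$, and uniformly in $t$, it satisfies $e[u](t)=e[Q_{0,\lambda(t)}]+o_{L^1}(1)$ and $\|\pa_tu(t)\|_{L^2}=o(1)$.
\end{proposition}

\begin{proof}
Let $T=1/(2v)$ and $P=p_0=0$, and set
\begin{gather*}
\lambda(t)=\begin{cases}1-v\rho_+(t),&t\le T/2,\\\frac12\big(1+v\rho_+(2T-2t)\big),&t\ge T/2,\end{cases}\\
\qf(t)=\sqrt v\,\big(\mathbf e(A_1)\varphi(t)+\mathbf e(A_2)\varphi(2t-2T)\big).
\end{gather*}
Let $\kappa$ equal $1$ on $[1,T-1]$ and vanish outside $[0,T]$. There are kicks at $0$ and $T$, with windows $W_1$ and $W_2$. Between the windows, the core solution is a rescaling of the time reversal of $\xi^v$. By \eqref{zv}, $f$ and its derivatives are $O(v^4)$ there, and so is $b$. As in Step 2 above, $\sum\varepsilon_j(S)^2\lesssim v$. Next,
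$$\int\Big(1-\frac tT\Big)b\,dt=\int_{W_1}b\,dt+O(v^2),\qquad\int\frac tT\,b\,dt=\int_{W_2}b\,dt+O(v^2).$$
By \eqref{bkick} and the Poincar\'e--Miranda theorem, both left-hand sides vanish for some $(A_1,A_2)\in[-A_*,A_*]^2$.

For this choice, $\int b=\int tb=0$ and $\int_{W_i}b=O(v^2)$. Hence $|\int hb|\lesssim v^2\sup|h|+v\sup|h'|$ for every $C^1$ function $h$, the suprema being over $[-R,T+R]$. Take $h=e^{i\omega t}$ and $h=e^{i\omega t}-1-i\omega t$, and use also $\|b\|_{L^1}\lesssim v$. We obtain $|\hat b(\omega)|\lesssim\min(v,\,v^2+v|\omega|,\,\omega^2)$, so that $\int|\hat b|^2|\omega|^{-3}d\omega\lesssim v^2|\log v|$. Lemma \ref{lem:lin} gives $\sup_t\|V(t)\|\lesssim\sqrt v$. We take $\Ic=[-R-8,T+R+8]$. The energy density is computed as in Step 5 above.
\end{proof}

\section{Proof of the main theorems}

Let $\Fb$ be given by either case of Proposition \ref{pr:target}. The base variable is now $(p,y)$. Let $Q^+=Q_{0,1}$, and let $Q^-=Q_{P,1}$ with $P=(\gamma_1(-L_1),y_1)$. By \eqref{bigF}, (S2) and \eqref{bubble}, these maps are harmonic, with energies $M+D$ and $M$. The density $e[Q_{P,\lambda}]$ depends on $P$ only through $\Fb(P)$.

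\step{1}{Episodes in a common target} By \eqref{bigF}, the maps of Proposition \ref{pr:half}, with $y\equiv0$, are episodes for $g_\Fb$. Now take the excursion along the $n$-th slide, with interval $\Ic$. We add the component
$$y(t,r)=\frac{y_n}\pi\int_0^\pi\phi_n(t+r\cos\phi)\,d\phi,$$
where $\phi_n\in C_c^\infty(\R)$ equals $1$ within distance $4$ of $\Ic$. This is a free wave. It vanishes for $r\le\operatorname{dist}(t,\operatorname{supp}\phi_n)$, and its energy is $\lesssim y_n^2\int|\hat\phi_n|^2|\omega|\,d\omega$. If $\phi_n$ is the average of $N$ consecutive dyadic dilates of a fixed bump function, the last integral is $O(1/N)$. So we can make this energy tend to zero as $n\to\infty$.

The metric involves $\Fb$ only where $H_1(\xi)\ne0$, hence only for $r\le3$. In the part of this region where $H_1(\xi)\neq 0$ we have $y=y_n$ if $t\in\Ic$, and $p=0$ if $t\notin\Ic$. In both cases \eqref{bigF} gives $\Fb(p,y)=F_n(p)$ and $\nabla\Fb(p,y)=(\nabla F_n(p),0)$. The enlarged map is therefore a wave map for $g_\Fb$. After enlarging $\Ic$, it is an episode of size $o(1)$ that satisfies \eqref{density}. We pass to a subsequence of the slides so that these sizes have a small sum.

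\step{2}{Concatenation} Let $(u_m,\Ic_m,V_m)_{m\ge1}$ be episodes from scale $\nu_m$ to scale $\nu_{m+1}$, whose sizes have a small sum. Translate them in time so that $\Ic_{m+1}$ follows $\Ic_m$ after a pause of length $10\nu_m$. The half-line before $\Ic_1$ also counts as a pause. On the open interval formed by $\Ic_m$ and its two adjacent pauses, set
\begin{equation}\label{sum}
u=u_m+\sum_{l\ne m}V_l .
\end{equation}
On that interval each $V_l$ with $l\ne m$ solves $\Lc V_l=0$ and vanishes for $r\le4\nu_m$. The series converges in the energy norm, uniformly in time, and its last component is uniformly small. So $u$ stays in the outer cap for $r\ge3\nu_m$, and it is a finite energy wave map. On the pause after $\Ic_m$, the formulas for $m$ and $m+1$ both equal $Q_{0,\nu_{m+1}}+\sum_lV_l$. Hence $u$ is well defined.

For the global solution we use only excursions, so that $\nu_m=1$. Then $u$ is defined on $\R^{1+2}$. The sum \eqref{sum} is locally finite, so $u$ is smooth.

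For the blow-up solution we use, for each $i\ge0$, the episode of Proposition \ref{pr:half} with $v=c\,2^{-i/2}$, rescaled to go from scale $2^{-i}$ to scale $2^{-i-1}$. Here $c>0$ is small and fixed. This episode has size $O(c^{1/2}2^{-i/4})$ and duration comparable to $2^{-i/2}/c$. Just before the one of index $i_n$ we insert the $n$-th excursion, rescaled to the scale $\mu_n=2^{-i_n}$. We take $i_n$ increasing so fast that this excursion lasts at most $2^{-n}$.

The total duration is then finite, and we translate time so that the intervals $\Ic_m$ accumulate at $t=0$. The sum \eqref{sum} is locally finite in $\{r<|t|\}$, so $u$ is smooth there. Stopping after finitely many episodes gives smooth wave maps that converge to $u$ as stated in Theorem \ref{th:blowup}. Finally, on the $m$-th interval we have $|t|\gtrsim\nu_m^{1/2}$, because of the duration of the later episodes. In both constructions, therefore, $\nu_m/|t|\to0$.

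\step{3}{Asymptotic behaviour} Each fixed $V_l$ vanishes on $B_t$ when $t$ is close to $T_+$. Since the sizes are summable, the energy norm on $B_t$ of the series in \eqref{sum} tends to zero. On $B_t$, the conclusions of Propositions \ref{pr:exc} and \ref{pr:half} thus hold for $u$, after rescaling. By \eqref{bubble} and \eqref{slidecons}, the main terms of \eqref{density} have total mass
$$M+2\pi F(\gamma(\log\lambda))+2\pi\alpha^2\log(1/\lambda)=M+2\pi K+o(1)=M+D+o(1).$$
Since $\nu_m/|t|\to0$, all but $o(1)$ of this mass lies in $B_t$. This proves (i).

For (ii), take $t_n'$ in the pause that follows the $n$-th excursion. There $u=Q^+(\cdot/\mu_n)+\sum_lV_l$, and the sum vanishes for $r\le4\mu_n$ and is $o(1)$ in the energy norm on $B_{t'_n}$.

For \eqref{neck}, let $t_n$ be the central time of the $n$-th excursion, let $\alpha_n$ be the slope of its slide, and let $\lambda_n=\mu_n\lambda(0)$. Then $F_n(P(0))=0$, so \eqref{density} gives \eqref{neck}. Moreover $2\pi\alpha_n^2\log(\mu_n/\lambda_n)\to2\pi K=D$.

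\step{4}{Failure of \eqref{srweak}} Let $h_n=\alpha_n|x|^{-1}\ind_{\lambda_n<|x|<\mu_n}$, so that $\|h_n\|_{L^2}^2\to D$. By \eqref{neck}, $|\pa u(t_n)|\ge\sqrt2\,h_n-o_{L^2}(1)$ on $B_{t_n}$. Hence
$$\liminf_{n\to\infty}\int|\pa u(t_n)|\,h_n\,dx\ge\sqrt2\,D .$$
On the other hand, if $f$ is bounded and has compact support, then
$$\sup_{x_0\in\R^2,\ \lambda>0}\ \int\frac1\lambda\Big|f\Big(\frac{x-x_0}\lambda\Big)\Big|\,h_n(x)\,dx\le C_f\,\alpha_n .$$
By density, this supremum tends to zero for every $f\in L^2$. If \eqref{srweak} held along a subsequence, multiplying it by $h_n$ and integrating would give $D=0$. This contradiction completes the proof of Theorems \ref{th:global}, \ref{th:blowup} and \ref{th:bg}.\qed

\appendix

\section{Construction of the slides}\label{app}

We prove Proposition \ref{pr:target}. In case (a) we use smooth approximations of a snowflake curve, built as in Assouad's embedding theorem \cite{As}. Whitney's example was derived from such curves by Norton \cite{No} and Haj\l asz \cite{Ha}.

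\step{1}{From a curve to a slide} Let $\Gamma:[0,\Lambda]\to\R^d$ be an embedded curve of unit speed, with $\Gamma(0)=0$ and $|\Gamma^{(j)}|\lesssim_j\delta^{1-j}$. We assume that $\delta\to0$ and $\Lambda\gtrsim\delta^{-4}$. Suppose that the parameter $\varpi(p)\in[0,\Lambda]$ of the point of $\Gamma$ nearest to $p$ is well defined within distance $2c_1\delta$ of $\Gamma$, for a fixed $c_1>0$. Suppose also that $|\nabla^j\varpi|\lesssim_j\delta^{1-j}$ for $j\geq 1$ wherever $0<\varpi<\Lambda$.

Let $\psi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$f(a)=K-\alpha\int_0^a\psi\Big(\frac{a'}\delta\Big)\psi\Big(\frac{\Lambda-a'}\delta\Big)da',\qquad a(\sigma)=\alpha\int_\sigma^0\psi(-\sigma')\psi(L+\sigma')\,d\sigma' .$$
We choose $\alpha\approx1/\Lambda$ so that $f(\Lambda)=0$, and then $L$ so that $a(-L)=\Lambda$. Let $\gamma=\Gamma\circ a$ and $I=a^{-1}([2\delta,\Lambda-2\delta])$. Let $F$ be any function with values in $[-\epsilon_0,K+1]$ that equals $f\circ\varpi$ on the closed $c_1\delta$-neighbourhood $\mathcal U$ of $\Gamma$.

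On $\mathcal U$ we have $|\nabla^j(f\circ\varpi)|\lesssim_j\alpha\delta^{1-j}$ for $j\ge1$. Since $\delta\gtrsim\alpha^{1/4}$, conditions (S1) and (S2) follow. On the curve, $\nabla\varpi=\Gamma'$. So $\gamma'=-\alpha\Gamma'\circ a=\nabla F(\gamma)$ on $I$. Finally $L-|I|\lesssim\delta/\alpha$, which gives (S3).

We fix $\chi_0\in C_c^\infty((\frac34,\frac54),[0,1])$ equal to $1$ near $1$.

\step{2}{Case \textup{(b)}} For large $n$ take $d=1$, $\Gamma(a)=a$, $\Lambda=2^n$, $\delta=1/n$ and $F_n=f$. Each derivative of $F_n$ is bounded uniformly in $n$. So the function
$$\Fb(p,y)=K+\sum_n\chi_0(y-n+1)\big(F_n(p)-K\big)$$
has the required properties, with $y_n=n$.

\step{3}{The curves for case \textup{(a)}} Let $m=k+3$. Let $(\mathbf b_i)_{i\in\mathbb Z/N\mathbb Z}$ be the standard basis of $\mathbb C^N=\R^d$, where $N$ is large in terms of $m$. With $\delta=2^{-n/m}$, define
$$C_n(x)=\sum_{j=0}^n2^{-j/m}\big(e^{i2^jx}-1\big)\mathbf b_j,\qquad x\in[0,1].$$
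Let $h=|x-x'|\in(0,1]$, let $j\le n$ be the largest index with $2^jh\le1$, and put $X=2^{j(1-1/m)}h$. Consider the $\mathbf b_j$-coordinate of $C_n(x)-C_n(x')$. The term of index $j$ has modulus at least $X/2$. The terms of lower index add up to at most $X\sum_{l\ge1}2^{-lN(1-1/m)}$. Terms of higher index occur only if $2^jh>\frac12$, and they add up to at most $4X\sum_{l\ge1}2^{-lN/m}$. For $N$ large we conclude that
$$|C_n(x)-C_n(x')|\ge X/4\gtrsim\min\big(h^{1/m},\,\delta^{1-m}h\big).$$
We also have $|C_n^{(j)}|\lesssim_j\delta^{1-mj}$ for $j\ge1$. In particular $|C_n'|\approx\delta^{1-m}$.

Let $\Gamma$ be the parametrisation of $C_n$ by arclength. It stays in a fixed ball and has length $\Lambda\approx\delta^{1-m}$. It satisfies $|\Gamma^{(j)}|\lesssim_j\delta^{1-j}$ and
\begin{equation}\label{chord}
|\Gamma(a)-\Gamma(a')|\gtrsim\min\big(|a-a'|,\,(|a-a'|/\Lambda)^{1/m}\big)\gtrsim\min(|a-a'|,\delta).
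\end{equation}
So $\Gamma/\delta$ has a tubular neighbourhood of uniform radius, with uniform bounds on the nearest point projection. Step 1 applies, with $\alpha\approx\delta^{m-1}$.

\step{4}{Extension and gluing} We use Whitney's extension theorem in the following form \cite[Chapter VI, Theorem 4]{Stein}. Consider a jet of order $k+1$ on a closed subset of $\R^d$. Suppose that its components are bounded by $C$, and that the Taylor remainder of each component of order $j$ is bounded by $C|p-p'|^{k+2-j}$. Then the jet extends to a function on $\R^d$ with $C^{k+1}$ norm at most $C_{k,d}\,C$.

We check this for the jet of $F=f\circ\varpi$ on $\mathcal U$, with $C$ independent of $n$. We have $|\nabla^jF|\lesssim\delta^{m-j}$ for $1\le j\le k+2$. If $|p-p'|\le c_1\delta$, the remainder bounds follow from Taylor's formula. If $|p-p'|\ge c_1\delta$, then $|\nabla^jF|\lesssim|p-p'|^{m-j}$. In this case the projections of $p$ and $p'$ on $\Gamma$ are at distance at most $3|p-p'|$, and \eqref{chord} gives
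$$|F(p)-F(p')|\le\alpha|\varpi(p)-\varpi(p')|\lesssim\alpha|p-p'|+|p-p'|^m\lesssim|p-p'|^m .$$
Every term of the remainder of order $j$ is thus $O(|p-p'|^{m-j})$. This suffices, because $\mathcal U$ has bounded diameter.

Compose the extension with a fixed smooth function $\R\to[-\epsilon_0,K+1]$ that is the identity on $[0,K]$. Then interpolate with the constant $K$ by a fixed cut-off outside a large ball. We obtain slides $(F_n,\gamma_n)$ for which $F_n-K$ is bounded in $C^{k+1}$ and has a fixed compact support. By the Arzel\`a--Ascoli theorem we may pass to a subsequence, indexed again by $n\ge1$, such that $\|F_n-F_\infty\|_{C^k}\le2^{-(k+1)n}$ for some $F_\infty$. Set $y_n=2^{-n}$ and
$$\Fb(p,y)=F_\infty(p)+\sum_{n\ge1}\chi_0(2^ny)\big(F_n(p)-F_\infty(p)\big).$$
The cut-offs have disjoint supports, and the series converges in $C^k$. Each $F_n$ equals $K$ near $0$, so $F_\infty(0)=K$ and $\nabla F_\infty(0)=0$. This gives \eqref{bigF}. Finally, $\Fb=K$ for large $|p|$, and $\Fb=F_\infty(p)$ for $y\notin(0,1)$. We can therefore restrict $\Fb$ to a large cube and extend it periodically, and we extend the $F_n$ periodically in the same way.\qed

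\begin{thebibliography}{99}

\bibitem{As} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983), 429--448.

\bibitem{CHS5} X. Chen, J. Holmer and S. Shen, \emph{Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

\bibitem{CHS3} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{On classification of non-radiative solutions for various energy-critical wave equations}, Adv. Math. 434 (2023).

\bibitem{Co} R. C\^ote, \emph{On the soliton resolution for equivariant wave maps to the sphere}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018).

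\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

\bibitem{EM} M. Engelstein and D. Mendelson, \emph{Non-uniqueness of bubbling for wave maps}, Ars Inven. Anal. (2022).

\bibitem{Gr} R. Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017).

\bibitem{Ha} P. Haj\l asz, \emph{Whitney's example by way of Assouad's embedding}, Proc. Amer. Math. Soc. 131 (2003), 3463--3467.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, arXiv:2106.10738.

\bibitem{JK} H. Jia and C. Kenig, \emph{Asymptotic decomposition for semilinear wave and equivariant wave map equations}, Amer. J. Math. 139 (2017).

\bibitem{LW} Y. Li and Y. Wang, \emph{An example of $\alpha$-harmonic map sequence for which energy identity is not true}, arXiv:1303.2862.

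\bibitem{No} A. Norton, \emph{Functions not constant on fractal quasi-arcs of critical points}, Proc. Amer. Math. Soc. 106 (1989), 397--405.

\bibitem{Pa} T. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).

\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).

\bibitem{St} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).

\bibitem{Tat} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).

\bibitem{Top} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).

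\bibitem{Wh} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935).

\bibitem{Zu} E. Zuazua, \emph{Exact controllability for semilinear wave equations in one space dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\end{thebibliography}

\end{document}
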